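\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{enumitem,fullpage}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{const}[theorem]{Construction}
\newtheorem*{maintheorem}{Main Theorem}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\disc}{disc}

\title[Decrease of the $u$-invariant]{On the decrease of the $u$-invariant in finite extensions}
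\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For all integers $a\geq b\geq 8$ we construct a Galois extension $L/F$ of degree less than $6a/b$ with $u(F)=a$ and $u(L)=b$. We also construct fields whose finite extensions all have $u$-invariant inversely proportional to their degree, up to a bounded error.
\end{abstract}

\maketitle

\section*{Introduction}

The \textit{$u$-invariant} $u(F)$ of a nonreal field $F$ of characteristic $\neq 2$ is the supremum of the dimensions of the anisotropic quadratic forms over $F$. Two basic problems are to find the values it takes and to describe how it changes under field extension. This article concerns the second problem: how far can the $u$-invariant fall in a finite extension of given degree?

Work on the first problem rests on towers of function fields of quadrics. The values $3$, $5$, and $7$ are impossible \cite[Proposition~XI.6.8]{lam}. Merkurjev realized all even values \cite{merkurjev}, Izhboldin the value $9$ \cite{izhboldin}, and Vishik the values $2^r+1$ with $r\geq3$ \cite{vishik}. Karpenko has recently realized all values not of the form $2^r-1$ or $2^r-3$ \cite{kar11,karany}. With a tower of the same kind, Cassady determined the possible values of the $m$-invariant, the least dimension of an anisotropic universal form \cite{cassady}.

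For the second problem there are two classical inequalities. Leep proved that $u(L)\leq \frac{d+1}{2}u(F)$ if $[L:F]=d$ \cite{leep}. In the other direction, Elman and Lam proved that
\begin{equation}\label{EL}
u(F)\leq 4\,u(L)
\end{equation}
for a quadratic extension $L/F$ \cite{el}. For well-behaved fields one expects $u(L)=u(F)$ (see the introduction of \cite{hhk}), and for quadratic extensions of nonreal fields this equality was once a folklore conjecture \cite[Conjecture~1.1]{ms}. Leep and Merkurjev showed that the $u$-invariant can grow \cite{lm}. We have not found in the literature a finite extension of nonreal fields in which it falls. Merkurjev's method can detect only a slow decrease: it certifies an anisotropic form of dimension $2n$ by a division algebra of index $2^{n-1}$, and a quadratic extension lowers this $n$ by at most one.

We show that the $u$-invariant can fall by a factor comparable to the degree, and that both values can be prescribed (see Theorems \ref{pairs} and \ref{all extensions}).

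\begin{maintheorem}\leavevmode
\begin{enumerate}[label=\textup{(\alph*)}]
\item Let $a\geq b\geq 8$ be integers and let $G$ be a finite $2$-group of order at least $3a/b$. There is a Galois extension $L/F$ of nonreal fields with group $G$ such that $u(F)=a$ and $u(L)=b$.
\item For each integer $m\geq0$ there is a nonreal field $F$ such that
\[
u(L)=9+4\left\lceil \frac{m}{[L:F]}\right\rceil
\]
for every finite extension $L/F$.
\end{enumerate}
\end{maintheorem}

By \eqref{EL}, the group in (a) must have order at least $\sqrt{a/b}$, so the true rate of decrease in such extensions is polynomial in the degree. We deduce from (a) and its proof the complete list of pairs $(u(F),u(L))$ with $u(L)\leq u(F)<\infty$ for finite Galois extensions of nonreal fields (Theorem~\ref{classification}). We also obtain quadratic extensions with $u(F)=2u(L)-4$ and $u(L)$ arbitrarily large, including some with $F$ real and $L=F(\sqrt{-1})$. Thus the constant $4$ in \eqref{EL} cannot be replaced by any number less than $2$. We do not determine the best constant. No earlier realization theorem is used, and $a$ and $b$ may be of the form $2^r-1$ or $2^r-3$.

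As in \cite{vishik}, we prove that a generic form stays anisotropic in a tower by showing that certain cycles stay irrational. Our cycles lie in the cohomology theory attached to the formal group of an elliptic curve, with coefficients in rings such as $\FF_2[v]/(v^r)$. For $r=1$ this is a Morava $K$-theory of height two, and Lavrenov and Sechin showed that function fields of large quadrics create no new rational cycles in Morava $K$-theory \cite{ls}. We add two ingredients. First, when $2=0$ in the coefficient ring, Weil restriction along a $2$-extension of degree $d$ turns such a statement modulo $v^s$ into one modulo $v^{ds}$. This produces the linear rate. Second, a computation with the class of the diagonal separates each dimension $N\geq 8$ from $N+1$. This produces the exact values.

Section \ref{background} fixes notation, and Section \ref{preliminaries} contains the results on rational cycles. The towers are described in Section \ref{construction}, and the Main Theorem is proved in Section \ref{proof}. Section \ref{examples} gives sharper examples in special cases and states what is left open.

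\section{Background and notation}\label{background}

Fields have characteristic $0$, except in Theorem \ref{classification}, where any characteristic $\ne2$ is allowed. Forms are non-degenerate quadratic forms, and our general references are \cite{ekm,lam}. A \textit{quadric} is the projective quadric of a form $\psi$ of dimension at least $3$, and $K(\psi)$ is its function field. The \textit{generic form} of dimension $N$ over $k$ is $\sum_{i\leq j}c_{ij}x_ix_j$, defined over the rational function field $k(c_{ij})$. A \textit{$2$-extension} is a finite extension contained in a Galois extension of $2$-power degree. We write $\Res_{K'/K}$ for Weil restriction.

Let $\Omega^*$ be algebraic cobordism and let $\LL$ be the Lazard ring. For a commutative ring $R$ equipped with a formal group law, put $A_R(X)=\Omega^*(X)\otimes_{\LL}R$. We use the following standard facts; see \cite{levmor}, and \cite[Section~2]{vy} for (A3).
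\begin{enumerate}[label=(A\arabic*)]
\item $A_R$ is an (ungraded) oriented cohomology theory on smooth varieties, whose value on any field is $R$. It has pull-backs, projective push-forwards, and Chern classes, and it satisfies homotopy invariance and the projective bundle formula. A smooth divisor $D$ has class $c_1(\mathcal O(D))$. Moreover $c_1(\mathcal L^{\otimes2})=[2](c_1(\mathcal L))$, where $[2](t)\in R[[t]]$ is the doubling series of the formal group law.
\item Restriction to an open subset is surjective. Hence so is restriction to the generic fiber of a dominant morphism. If $Z\subset X$ is smooth and closed, the kernel of $A_R(X)\to A_R(X\setminus Z)$ is the image of $A_R(Z)$.
\item If $X$ is smooth, projective, and cellular, then $\Omega^*(X)$ is a free graded $\LL$-module of finite rank, is unchanged by field extension, and satisfies $\Omega^*(X)\otimes_{\LL}\ZZ=\mathrm{CH}^*(X)$. The K\"unneth formula holds for products of such varieties.
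\end{enumerate}

Below, $X$ and $Y$ always denote products of Weil restrictions of quadrics over a field $K$. Then $\ol X=X_{\ol K}$ is a product of split quadrics, so it is cellular. All its closed points have the same class, denoted $\pt$ or $\pt_X$. By (A3), the group $A_R(\ol X)$ does not change when $K$ is enlarged.

A class in $A_R(\ol X)$ is \textit{rational} over an extension $E/K$ if it comes from $A_R(X_E)$. Classes rational over $K$ are fixed by $\Gal(\ol K/K)$. A class rational over the union of a chain of fields is rational over a member of the chain. For $z\in A_R(\ol Y\times\ol X)$ we define an $R$-linear map
\[
z_*\colon A_R(\ol Y)\to A_R(\ol X),\qquad z_*(\alpha)=\mathrm{pr}_{X*}(z\cdot \mathrm{pr}_Y^*\alpha).
\]

We use three kinds of coefficient rings. In each of them $[2](t)$ is a unit multiple of $t\,p(t)$ for a monic polynomial $p$:
\[
\begin{array}{l|l|l}
\text{ring} & \text{formal group} & p(t)\\ \hline
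\bK_j=\ZZ/2^j & \text{multiplicative, } x+y-xy & t-2\\
\bE_r=\FF_2[v]/(v^r) & \text{elliptic} & t^3+vt\\
\bW=\ZZ/4 & \text{elliptic} & t^3-2
\end{array}
\]
The last two come from the formal group of the Weierstrass cubic $y^2+wxy+y=x^3$ over $\ZZ[w]$, for which $[2](t)=2t-wt^2-7t^4+\cdots$ (see \cite[Chapter~IV]{silverman}). Over $\FF_2[[w]]$ this series has derivative zero, so it is a series in $t^2$. By Weierstrass preparation it is a unit times $t^2(t^2+v)$ for some uniformizer $v$ of $\FF_2[[w]]$. This defines $\bE_r$. For $w=0$, homogeneity shows that $[2](t)/t$ is a series in $t^3$, so over $\ZZ/4$ it is a unit times $t^3-2$. This defines $\bW$. Note that $\bE_r$ and $\bW$ both reduce to the same formal group law over $\bE_1=\FF_2$. From now on $R$ and $S$ denote rings from this table.

\section{Preliminary results}\label{preliminaries}

Let $Q$ be a quadric and put $h=c_1(\mathcal O(1))$. The subring $R[h]\subset A_R(\ol Q)$ consists of rational classes. We work with the quotient $R[h]$-module
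\[
M_R(Q)=A_R(\ol Q)/R[h].
\]
The structure of $A_R(\ol Q)$ is well known (see, e.g., \cite{glps}). We need it in the following form.

\begin{lemma}\label{module}
Let $Q$ be the quadric of a form $q$ of dimension $N$ over $K$, and let $n=\lfloor N/2\rfloor$. Then
\[
M_R(Q)\cong
\begin{cases}
R[t]/(t^n,\,p(t)) & \text{if $N$ is odd},\\
R[t]/(t^n,\,t\,p(t)) & \text{if $N$ is even},
\end{cases}
\]
where $h$ acts as $t$ and $\pt$ corresponds to $t^{n-1}$. The Galois action on $A_R(\ol Q)$ is trivial if $N$ is odd, and it factors through $\Gal(K(\sqrt{\disc q})/K)$ if $N$ is even.
\end{lemma}

\begin{proof}
Let $\ell$ be the class of a maximal linear subspace $\mathbb P^{n-1}\subset\ol Q$. Then $h^{n-1}\ell=\pt$ and $h^n\ell=0$. The classes $h^i$ and $h^i\ell$ with $0\leq i<n$ form a basis of the Chow group \cite[\S68]{ekm}, and therefore of $\Omega^*(\ol Q)$ by (A3). Since $\LL$ lives in non-negative dimensions, $h^n$ is an $\LL$-linear combination of the $h^i\ell$ alone.

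Push-forward to $\mathbb P^{N-1}$ sends the $h^i\ell$ to the independent classes $H^{N-n+i}$, where $H$ is the hyperplane class, and it sends $h^n$ to $H^n\,[2](H)$. Hence $h^n=P(h)\ell$, where $P(t)=[2](t)/t$ if $N$ is odd and $P(t)=[2](t)$ if $N$ is even. The map $t^i\mapsto h^i\ell$ now gives the isomorphism.

Finally, $\ell$ depends only on the connected family containing the subspace. There is one family if $N$ is odd. If $N$ is even there are two, each defined over $K(\sqrt{\disc q})$.
\end{proof}

Reducing $t^{n-1}$ modulo $p(t)$ or $t\,p(t)$ gives the following formulas.

\begin{cor}\label{point}
The image of $\pt$ in $M_R(Q)$ is as follows.
\begin{enumerate}[label=\textup{(\alph*)}]
\item For $R=\bK_j$ it is $2^{n-1}$ if $N=2n+1$, and $2^{n-2}t$ if $N=2n$.
\item For $R=\bE_r$ and $N=4s+1$, $4s+2$, $4s+3$, $4s+4$ with $s\geq1$, it is respectively
\[
v^{s-1}t,\qquad v^{s-1}t^2,\qquad v^{s-1}t^2,\qquad v^{s-1}t^3.
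\]
\item For $R=\bW$ it is divisible by $2$ if $N\geq9$, and it is zero if $N\geq15$. It equals $2t$ if $N=11$ and $2t^2$ if $N=12$.
\end{enumerate}
\end{cor}

We next describe how the rational classes change under field extension. For Morava $K$-theory, the case of a large quadric $Y$ in part (a) is in \cite{ls}.

\begin{lemma}\label{function field}
Let $X$ and $Y$ be defined over $K$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Every class in $A_R(\ol X)$ that is rational over $K(Y)$ equals $z_*(\pt_Y)$ for some $K$-rational $z\in A_R(\ol Y\times\ol X)$. In particular, it is $K$-rational if $\pt_Y$ is.
\item A purely transcendental extension creates no new rational classes.
\item If $\Gal(\ol K/K)$ acts trivially on $A_R(\ol X)$, then a finite extension of odd degree creates no new rational classes.
\end{enumerate}
\end{lemma}

\begin{proof}
By (A2), a class on $X_{K(Y)}$ lifts to a class $z$ on $Y\times X$. By homotopy invariance, a class on $\ol Y$ has the same restriction in $R$ to the generic point and to a closed point of the open cell. By the K\"unneth formula, the restriction of $z$ to the geometric generic fiber is therefore $z_*(\pt_Y)$. This proves (a), and (b) follows by taking $Y=\mathbb P^1$. In (c), push-forward along the extension multiplies the image of a class in $A_R(\ol X)$ by the degree, which is a unit of $R$.
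\end{proof}

For an ideal $\fb\subset R$ and a power $d$ of $2$, put
\[
\fb^{[d]}=\fb^d+2\,\fb^{d/2}+4\,\fb^{d/4}+\dots+d\,\fb.
\]
Thus $(2)^{[d]}=(2d)$, and $(v^s)^{[d]}=(v^{ds})$ in $\bE_r$. The next result is the source of the linear rate in the Main Theorem. For Weil restriction of cycles in Chow groups, see \cite{karweil}.

\begin{prop}\label{weil}
Let $K'/K$ be a $2$-extension of degree $d$, let $Q$ be a quadric over $K'$ with $\pt\in\fb M_R(Q)$, and let $Y=\Res_{K'/K}Q$. Let $X$ be defined over $K$. Suppose that some subgroup $\Gamma\subset\Gal(\ol K/K)$ acts trivially on $A_R(\ol X)$ and transitively on the set $T$ of $K$-embeddings $K'\to\ol K$. If $\fb^{[d]}=0$, then every class in $A_R(\ol X)$ that is rational over $K(Y)$ is rational over $K$.
\end{prop}

\begin{proof}
Choose $g\in R[t]$ with $\pt-g(h)\in\fb A_R(\ol Q)$. We have $\ol Y=\prod_{\tau\in T}Q_\tau$. Let $h_\tau$ and $\pt_\tau$ be the classes pulled back from the factor $Q_\tau$, and put $\varepsilon_\tau=\pt_\tau-g(h_\tau)\in\fb A_R(\ol Y)$. Then
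\[
\pt_Y=\prod_{\tau\in T}\bigl(g(h_\tau)+\varepsilon_\tau\bigr)=\sum_{U\subset T}\omega_U,
\qquad
\omega_U=\prod_{\tau\in U}\varepsilon_\tau\prod_{\tau\notin U}g(h_\tau).
\]
We have $\omega_U\in\fb^{|U|}A_R(\ol Y)$, and $\gamma\omega_U=\omega_{\gamma U}$ for $\gamma\in\Gamma$.

Pull $\mathcal O(1)$ back along the canonical map $Y_{K'}\to Q$ and push it forward to $Y$. This gives a vector bundle on $Y$ whose Chern roots over $\ol K$ are the $h_\tau$. The class $\omega_\emptyset$ is a symmetric polynomial in the $h_\tau$, so it is $K$-rational.

Let $z\in A_R(\ol Y\times\ol X)$ be $K$-rational. For $\gamma\in\Gamma$ we have
\[
z_*(\omega_{\gamma U})=\gamma z_*(\omega_U)=z_*(\omega_U).
\]
The group $\Gamma$ acts on $T$ through a $2$-group, so the orbit of a non-empty subset $U$ has $2^i$ members for some $i$. These members cover $T$, so $2^i|U|\geq d$. The contribution of this orbit to $z_*(\pt_Y)$ is $2^iz_*(\omega_U)$, which vanishes because $2^i\fb^{|U|}\subset\fb^{[d]}=0$. Hence $z_*(\pt_Y)=z_*(\omega_\emptyset)$ is $K$-rational, and Lemma \ref{function field}(a) applies.
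\end{proof}

We now introduce the property that will be carried through our towers. In $M_S(Q)\otimes_S M_S(Q)$ we write $x=t\otimes1$ and $y=1\otimes t$. We call an element \textit{balanced} if it is killed by $x-y$.

\begin{definition}\label{pseudogeneric}
To a dimension $N$ we attach a ring $R$, and sometimes a second ring $S$, according to one of the following types.
\begin{enumerate}[label=(\Roman*)]
\item $N=2n\geq4$ and $R=\bK_{n-1}$. There is no $S$.
\item $N\geq8$, $N\neq11$, and $R=\bE_r$ with $r=\lfloor (N-1)/4\rfloor$. If $N\equiv0\pmod 4$ there is no $S$. If $N\equiv1,2\pmod4$ then $S=\bE_1$. If $N\equiv3\pmod 4$ then $S=\bW$.
\item $N=11$, $R=\bW$, and $S=\bE_1$.
\end{enumerate}
A form of dimension $N$ over $K$, with quadric $X$, is \textit{pseudogeneric} of the given type if
\begin{enumerate}[label=(P\arabic*)]
\item every $K$-rational class in $A_R(\ol X)$ lies in $R[h]$;
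\item when $S$ is defined, every $K$-rational class in $A_S(\ol X)$ lies in $S[h]$, and every $K$-rational class in $A_S(\ol X\times\ol X)$ has balanced image in $M_S(X)\otimes M_S(X)$.
\end{enumerate}
\end{definition}

Every $N\geq4$ other than $5$ and $7$ has at least one type. Being pseudogeneric passes to unions of chains of fields, to purely transcendental extensions, and to subfields over which the form is defined.

\begin{lemma}\label{generic}
Pseudogeneric forms are anisotropic. The generic form of dimension $N$ over any field is pseudogeneric of each type available for $N$.
\end{lemma}

\begin{proof}
Let $n=\lfloor N/2\rfloor$, and let $P$ be $p$ or $tp$ according as $N$ is odd or even. For each type, the formulas of Corollary \ref{point} show that $t^{n-1}\neq0$ in $R[t]/(P)$. Since $t$ is nilpotent in this ring, $t^{n-1}\notin(t^n)$. Thus $\pt\notin R[h]$, and (P1) implies that $X$ has no rational point.

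Now let $X$ be the generic quadric over $k$, and let $\mathcal V$ be the affine space of all quadratic forms in $N$ variables over $k$. The variety of pairs $(q,\xi)\in\mathcal V\times\mathbb P^{N-1}$ with $q(\xi)=0$ is a vector bundle over $\mathbb P^{N-1}$, and $X$ is its generic fiber over $\mathcal V$. By (A1) and (A2), the powers of $h$ span the cohomology of $X$ with any coefficients.

Similarly, the triples $(q,\xi_1,\xi_2)$ with $\xi_1\neq\xi_2$ and $q(\xi_1)=q(\xi_2)=0$ form a vector bundle over the complement of the diagonal in $\mathbb P^{N-1}\times\mathbb P^{N-1}$. By (A2), $A_S(X\times X)$ is spanned by the classes $h_1^ih_2^j$ and $h_1^i\Delta$, where $\Delta$ is the class of the diagonal and $h_1,h_2$ come from the two factors. The former map to zero in $M_S(X)\otimes M_S(X)$. The latter have balanced images because $h_1\Delta=h_2\Delta$.
\end{proof}

The following two lemmas restrict the correspondences from a larger quadric to a pseudogeneric one.

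\begin{lemma}\label{diagonal}
Let $S$ be $\bE_1$ or $\bW$, and let $Y$ be a quadric with $\pt\in S[h]$. Let $\delta$ be the image of the diagonal in $M_S(Y)\otimes M_S(Y)$. Then the elements $x^i\delta$, $i\geq0$, span the balanced elements over $S$.
\end{lemma}

\begin{proof}
By Lemma \ref{module} and the hypothesis, $M_S(Y)=S[t]/(P)$, where $P$ is $p$ or $tp$. Indeed, $t^{n-1}\in(t^n)$ in $S[t]/(P)$ forces $t^{n-1}=0$. Put
\[
B=\frac{P(x)-P(y)}{x-y}.
\]
Over $S[y]/(P(y))$ we have $P(x)=(x-y)B$, and $x-y$ is monic in $x$. So the balanced elements are exactly the multiples of $B$, and they are spanned over $S$ by the $x^iB$. Hence $\delta=g(x)B$ for some polynomial $g$, and we must show that $g(0)$ is a unit. We may reduce to $S=\bE_1=\FF_2$. It then suffices to prove that the tensor $\delta$ is non-degenerate, since multiples of $x$ are degenerate.

Let $V=A_S(\ol Y)$ and $J=S[h]$. Let $\langle\alpha,\beta\rangle\in\FF_2$ be the push-forward of $\alpha\beta$ to the point. This pairing on $V$ is non-degenerate, by the K\"unneth formula and the identity $\Delta_*=\mathrm{id}$. It identifies the dual of $V/J$ with $J^\perp$, and it identifies $\delta$ with the restriction of the pairing to $J^\perp$. The radical of this restriction is $J\cap J^\perp$, which is an ideal of $J$.

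The ring $J$ is a truncated polynomial ring in $h$, and $\pt$ is a non-zero element of $J$ killed by $h$. So every non-zero ideal of $J$ contains $\pt$. But $\langle\pt,1\rangle=1$, so $\pt\notin J^\perp$. Therefore $J\cap J^\perp=0$.
\end{proof}

\begin{lemma}\label{linear algebra}
Let $f$ be an $S$-linear map such that $f\otimes f$ sends balanced elements to balanced elements.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $S=\FF_2$ and $f\colon S[t]/(t^3)\to S[t]/(t^4)$, then $f(t^2)\in(t^3)$.
\item If $S=\FF_2$ and $f\colon S[t]/(t^4)\to S[t]/(t^3)$, then $f(t^2)\in(t^2)$.
\item If $S=\ZZ/4$ and $f\colon S[t]/(t^4-2t)\to S[t]/(t^3-2)$, then $f(t^3)\in(2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a), the element $x^2y^2$ is balanced, so $\alpha=f(t^2)$ satisfies $t\alpha\otimes\alpha=\alpha\otimes t\alpha$. Thus $t\alpha$ is a scalar multiple of $\alpha$. Since $t$ is nilpotent, $t\alpha=0$.

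We treat (b) and (c) together, with $2=0$ in case (b). In the source, the following elements are balanced:
\begin{align*}
B&=x^3+x^2y+xy^2+y^3-2,\\
xB&=x^3y+x^2y^2+xy^3,\\
x^3B&=2x^2y+2xy^2+x^3y^3.
\end{align*}
In the target, the balanced elements are spanned by
\[
x^2+xy+y^2,\qquad 2+x^2y+xy^2,\qquad 2x+2y+x^2y^2.
\]
So a balanced element $\sum e_{ij}x^iy^j$ of the target satisfies
\begin{equation}\label{relations}
e_{00}=2e_{21},\qquad e_{10}=2e_{22},\qquad e_{11}=e_{20}.
\end{equation}
Write $f(t^i)=a_i+b_it+c_it^2$, and first apply \eqref{relations} modulo $2$.
\begin{itemize}
\item The image of $x^3B$ gives $a_3^2\equiv0$ and $b_3^2\equiv c_3a_3$. Hence $a_3\equiv b_3\equiv0$.
\item The image of $xB$ gives $a_2^2\equiv0$, and then $b_2^2\equiv c_3a_1$.
\item The image of $B$ has $e_{10}\equiv b_2a_1$, so $b_2a_1\equiv0$.
\end{itemize}
It follows that $b_2^3\equiv0$. Thus $a_2,b_2,a_3,b_3$ all lie in $2S$, which proves (b).

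If $S=\ZZ/4$, the image of $x^3B$ has
\[
e_{10}=2b_2a_1+2b_1a_2+b_3a_3=0,\qquad e_{22}=c_3^2.
\]
By \eqref{relations}, $2c_3^2=0$. So $c_3$ is also even, which proves (c).
\end{proof}

\begin{prop}\label{remains pseudogeneric}
Let $q$ be a pseudogeneric form of dimension $N$ over $K$, and let $\psi$ be a form over $K$ with $\dim\psi>N$. Then $q$ is pseudogeneric of the same type over $K(\psi)$.
\end{prop}

\begin{proof}
Let $\psi'\subset\psi$ be a subform of dimension $N+1$. The field $K(\psi')(\psi)$ contains $K(\psi)$ and is purely transcendental over $K(\psi')$. So we may assume $\dim\psi=N+1$. Let $X$ and $Y$ be the quadrics of $q$ and $\psi$.

In type (I), and in type (II) with $4\mid N$, Corollary \ref{point} gives $\pt_Y\in R[h]$. The claim then follows from Lemma \ref{function field}(a). In the other cases Corollary \ref{point} gives $\pt_Y\in S[h]$. So (P2) holds over $K(Y)$, by Lemma \ref{function field}(a) applied to $X$ and to $X\times X$.

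It remains to prove (P1). By Lemma \ref{function field}(a) and linearity, it suffices to show that $z_*(\pt_Y)$ vanishes in $M_R(X)$ for every $z\in\Omega^*(Y\times X)$. The classes $z_*(h^i)$ are $K$-rational. So, by (P1) and (P2) over $K$, the map $z_*$ induces linear maps
\[
f_R\colon M_R(Y)\to M_R(X),\qquad f_S\colon M_S(Y)\to M_S(X).
\]
They have a common reduction $\ol f$ with coefficients in $\bE_1$.

Consider the class $(z_*\otimes z_*)(h_1^i\Delta_Y)\in A_S(\ol X\times\ol X)$. It is the push-forward of the product of $h^i$ and the two pull-backs of $z$ to $Y\times X\times X$, so it is $K$-rational. By (P2) its image $(f_S\otimes f_S)(x^i\delta)$ is balanced. By Lemma \ref{diagonal}, $f_S\otimes f_S$ therefore preserves balanced elements. In the dimensions at hand, the relation $t^n=0$ of Lemma \ref{module} is redundant over $S$ for both $X$ and $Y$. Hence Lemma \ref{linear algebra} applies to $f_S$.

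There are four cases. In each, we read off $\pt_Y$ from Corollary \ref{point} and the relations in $M_R(X)$ from Lemma \ref{module}. In the first three, $R=\bE_r$.
\begin{itemize}
\item $N=4r+1$. Here $\pt_Y=v^{r-1}t^2$, and $v^{r-1}t^2=t^{2r}=0$ in $M_R(X)$. Lemma \ref{linear algebra}(b) gives $\ol f(t^2)\in(t^2)$.
\item $N=4r+2$. Here $\pt_Y=v^{r-1}t^2$, and $v^{r-1}t^3=t^{2r+1}=0$ in $M_R(X)$. Lemma \ref{linear algebra}(a) gives $\ol f(t^2)\in(t^3)$.
\item $N=4r+3\geq15$. Here $\pt_Y=v^{r-1}t^3$. Lemma \ref{linear algebra}(c) gives $\ol f(t^3)=0$.
\item $N=11$ and $R=\bW$. Here $\pt_Y=2t^2$, and $2t^2=t^5=0$ in $M_R(X)$. Lemma \ref{linear algebra}(b) gives $\ol f(t^2)\in(t^2)$.
\end{itemize}
The scalar $v^{r-1}$, respectively $2$, kills the maximal ideal of $R$. So $f_R(\pt_Y)=0$ in every case.
\end{proof}

\section{The main construction}\label{construction}

We use Merkurjev's tower \cite{merkurjev} with one more kind of step. To make a form over a finite extension $E'/E$ isotropic, we adjoin to $E$ the function field of $Y=\Res_{E'/E}Q$, where $Q$ is its quadric. This works because $Y(E_1)=Q(E'\otimes_EE_1)$ for every extension $E_1/E$. The variety $Y$ is geometrically integral, so $E(Y)/E$ is a regular extension. When we adjoin a set of function fields, we well-order the set, adjoin them one at a time, and take unions at limit ordinals.

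The first version of the construction controls a single extension.

\begin{const}\label{first}
Let $k'/k$ be a Galois $2$-extension of degree $d$. Let $a\geq b$ be two dimensions, each with a chosen type. Let $F_0$ be the rational function field over $k$ in the coefficients of two independent generic forms $q_a$ and $q_b$, of dimensions $a$ and $b$. Given $F_i$, put $L_i=k'\otimes_kF_i$, and obtain $F_{i+1}$ by adjoining the function fields of
\begin{enumerate}[label=\textup{(\roman*)}]
\item the quadrics of all forms of dimension $a+1$ over $F_i$;
\item the varieties $\Res_{L_i/F_i}Q$, for the quadrics $Q$ of all forms of dimension $b+1$ over $L_i$.
\end{enumerate}
Put $F=\bigcup_iF_i$ and $L=k'\otimes_kF$.
\end{const}

Since $F/k$ is regular, $L/F$ is a Galois extension of fields with group $\Gal(k'/k)$.

\begin{prop}\label{criterion}
Suppose that each ring $C\in\{R,S\}$ attached to $a$ has an ideal $\fb$ with $\fb^{[d]}=0$ such that $\pt\in\fb M_C(Q)$ for the quadrics $Q$ of forms of dimension $b+1$. Then $F$ is nonreal, $u(F)=a$, and $u(L)=b$.
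\end{prop}

\begin{proof}
By construction, all forms of dimension $a+1$ over $F$ and all forms of dimension $b+1$ over $L$ are isotropic. In particular $F$ is nonreal. By Lemma \ref{generic}, $q_a$ is pseudogeneric over $F_0$ and $q_b$ is pseudogeneric over $L_0$. By the same lemma, it suffices to show that these two properties survive each single step $E\subset E(Y)$ of the tower. Put $E'=k'\otimes_kE$.

Over $E'$, the variety $Y$ is a product of quadrics of forms of dimension greater than $b$. So $q_b$ is pseudogeneric over $E'(Y)$ by Proposition \ref{remains pseudogeneric}.

For $q_a$, a step of kind (i) is also covered by Proposition \ref{remains pseudogeneric}. Consider a step of kind (ii), and let $X$ be the quadric of $q_a$. The discriminant of $q_a$ is not a square in $L_0$, and $E/F_0$ is regular. Hence $E'$ and $E(\sqrt{\disc q_a})$ are linearly disjoint over $E$. The absolute Galois group of $E(\sqrt{\disc q_a})$ therefore acts transitively on the $E$-embeddings of $E'$. By Lemma \ref{module} it acts trivially on $A_C(\ol X)$ and on $A_C(\ol X\times\ol X)$. Proposition \ref{weil}, applied to $X$ and to $X\times X$, shows that (P1) and (P2) hold over $E(Y)$.
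\end{proof}

The second version controls all finite extensions at once. Let $m\geq0$ be an integer. An \textit{$m$-step} over a field $E$ is an extension of one of the following kinds:
\begin{enumerate}[label=(\arabic*)]
\item a rational function field in one variable;
\item a finite extension of odd degree;
\item the function field of $\Res_{E'/E}Q$, where $E'/E$ is a $2$-extension of degree $d\geq1$ and $Q$ is the quadric of a form over $E'$ of dimension greater than $9+4\lceil m/d\rceil$.
\end{enumerate}
An \textit{$m$-tower} is an extension obtained by a well-ordered sequence of $m$-steps, with unions at limit ordinals.

\begin{prop}\label{towers}
Let $E_1/E$ be an $m$-tower.
\begin{enumerate}[label=\textup{(\alph*)}]
\item A pseudogeneric form of dimension $9+4m$ over $E$ is pseudogeneric over $E_1$.
\item If $L/E$ is a $2$-extension of degree $e$, then $L\otimes_EE_1$ is a field, and it is an $\lceil m/e\rceil$-tower over $L$.
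\end{enumerate}
\end{prop}

\begin{proof}
It suffices to treat a single $m$-step.

(a) The type is (II), with $R=\bE_{m+2}$ and $S=\bE_1$. The dimension is odd, so all Galois actions involved are trivial. Steps of kinds (1) and (2) are covered by Lemma \ref{function field}, and steps of kind (3) with $d=1$ by Proposition \ref{remains pseudogeneric}. If $d\geq2$, Corollary \ref{point}(b) gives $\pt\in v^sM_R(Q)$ with $s=\lceil m/d\rceil+1$. Since $ds\geq m+2$, Proposition \ref{weil} applies with $\fb=(v^s)$, for both $R$ and $S$.

(b) A step is either regular or of odd degree, so $L\otimes_EE_1$ is a field, and it is a $2$-extension of $E_1$ of degree $e$. The remaining claim is clear for kinds (1) and (2). For kind (3), write $L\otimes_EE'=\prod_jL_j'$. Each $L_j'/L$ is a $2$-extension, say of degree $d_j$, and
\[
(\Res_{E'/E}Q)_L=\prod_j\Res_{L_j'/L}Q_{L_j'}.
\]
Since $L_j'$ contains $E'$, we have $ed_j\geq d$. Therefore
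\[
\bigl\lceil\lceil m/e\rceil/d_j\bigr\rceil=\lceil m/(ed_j)\rceil\leq\lceil m/d\rceil.
\]
Adjoin the function fields of the factors one after another. These extensions are regular, so the degrees $d_j$ do not change, and each of them is an $\lceil m/e\rceil$-step.
\end{proof}

\begin{const}\label{second}
Fix $m\geq0$ and let $F_0=\mathbb C$. Obtain $F_{i+1}$ from $F_i$ in three stages.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Adjoin an infinite sequence of indeterminates.
\item Adjoin the function fields of all varieties $\Res_{E'/F_i}Q$ that occur in $m$-steps of kind \textup{(3)} over $F_i$.
\item Pass to the fixed field of a Sylow pro-$2$ subgroup of the absolute Galois group.
\end{enumerate}
Put $F=\bigcup_iF_i$.
\end{const}

Stage (iii) is a well-ordered union of finite extensions of odd degree. So $F$ is an $m$-tower over each field that occurs in the construction. Also, every finite extension of each $F_i$ is a $2$-extension.

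\section{Proof of the main theorem}\label{proof}

We begin with part (a) of the Main Theorem.

\begin{theorem}\label{pairs}
Let $a\geq b\geq8$ and let $G$ be a finite $2$-group of order $d\geq3a/b$. There is a Galois extension $L/F$ of nonreal fields with group $G$ such that $u(F)=a$ and $u(L)=b$.
\end{theorem}

\begin{proof}
Let $k'=\mathbb C(x_g: g\in G)$ and $k=(k')^G$. Give each of $a$ and $b$ type (II), or type (III) if it equals $11$, and carry out Construction \ref{first}. We check the hypothesis of Proposition \ref{criterion}.

For the rings $\bW$ and $\bE_1$, take $\fb=(2)$. Since $b+1\geq9$, Corollary \ref{point} gives $\pt\in\fb M_C(Q)$. Since $d\geq2$, we have $\fb^{[d]}=(2d)=0$.

For the ring $\bE_r$ with $r=\lfloor(a-1)/4\rfloor$, take $\fb=(v^s)$ with $s=\lfloor(b-4)/4\rfloor$. Corollary \ref{point}(b) gives $\pt\in\fb M_C(Q)$. For $8\leq b\leq11$ we have $s=1$, and for $b\geq11$ we have $s\geq(b-7)/4$. In both cases $s\geq b/11$. Therefore $ds\geq3a/11>r$, and $\fb^{[d]}=(v^{ds})=0$.
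\end{proof}

Next we prove part (b).

\begin{theorem}\label{all extensions}
The field $F$ of Construction \ref{second} satisfies $u(L)=9+4\lceil m/[L:F]\rceil$ for every finite extension $L/F$.
\end{theorem}

\begin{proof}
Let $e=[L:F]$ and $N=9+4\lceil m/e\rceil$. For some $i$ there is an extension $L_i/F_i$ of degree $e$ with $L=L_i\otimes_{F_i}F$. For $j\geq i$ put $L_j=L_i\otimes_{F_i}F_j$. This is a $2$-extension of $F_j$ of degree $e$.

A form of dimension $N+1$ over $L$ is defined over some $L_j$. By stage (ii) of the construction it is isotropic over $L_{j+1}$. Hence $u(L)\leq N$.

Let $E$ be the field generated over $F_i$ by the first $N(N+1)/2$ indeterminates of stage (i). The generic form $q$ of dimension $N$ over $L_i$ is defined over $L_i\otimes_{F_i}E$, and it is pseudogeneric there by Lemma \ref{generic}. Since $F/E$ is an $m$-tower, Proposition \ref{towers}(b) shows that $L$ is an $\lceil m/e\rceil$-tower over $L_i\otimes_{F_i}E$. By Proposition \ref{towers}(a), $q$ is pseudogeneric over $L$, and hence anisotropic. Thus $u(L)=N$.
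\end{proof}

To finish, we settle the values $b<8$, which gives a complete list of pairs.

\begin{theorem}\label{classification}
Let $a\geq b$ be positive integers. There is a finite Galois extension $L/F$ of nonreal fields of characteristic $\neq2$ with $u(F)=a$ and $u(L)=b$ if and only if one of the following holds:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $b\geq8$;
\item $b\in\{4,6\}$ and $a$ is even;
\item $a=b\in\{1,2\}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Case (a) occurs by Theorem \ref{pairs}. For (c), take $L=F=\mathbb C$ or $L=F=\mathbb C((t))$. For (b), use Construction \ref{first} with type (I) for both $a$ and $b$, and with $d=2^{a/2-2}$. Since $b+1\geq5$, Corollary \ref{point}(a) allows us to take $\fb=(2)$. Then $\fb^{[d]}=(2d)=0$ in $\bK_{a/2-1}$, and Proposition \ref{criterion} applies.

Conversely, let $L/F$ be as in the statement. We claim that $u(L)<2^n$ implies $I^nF=0$. This going-down argument is standard (compare \cite{el}). Write $H^j$ for Galois cohomology with coefficients in $\ZZ/2$. All $n$-fold Pfister forms over $L$ are hyperbolic, so $H^j(L)=0$ for $j\geq n$ by the Milnor conjecture \cite{voevodsky}.

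Suppose that $E$ is nonreal and that $E'=E(\sqrt c)$ is a quadratic extension with $H^j(E')=0$ for all $j\geq n$. The exact sequence
\[
H^j(E')\xrightarrow{\ \mathrm{cor}\ }H^j(E)\xrightarrow{\ \cup\,(c)\ }H^{j+1}(E)
\]
shows that multiplication by $(c)$ is injective in degrees $\geq n$. But $(c)^{i+1}=(c)(-1)^i$ vanishes for large $i$, because $E$ is nonreal. So $H^j(E)=0$ for $j\geq n$. Repeating this, we descend from $L$ to the fixed field of a Sylow $2$-subgroup of $\Gal(L/F)$. Restriction along an extension of odd degree is injective, so $H^n(F)=0$. By \cite{ovv} and the Arason--Pfister Hauptsatz, $I^nF=0$. This proves the claim.

If $b=1$, the claim gives $IF=0$, so $a=1$. If $b=2$, it gives $I^2F=0$, so $a=2$. If $b\in\{4,6\}$, it gives $I^3F=0$, and a finite $u$-invariant greater than $1$ is then even \cite[Section~XI.6]{lam}. Finally, $b\neq3,5,7$.
\end{proof}

\section{Examples}\label{examples}

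The constant $3$ in Theorem \ref{pairs} only absorbs rounding errors. For multiples of $4$ the construction gives more.

\begin{example}[Dividing the $u$-invariant by the degree]\label{exact}
Let $G$ be a finite $2$-group of order $d$, let $s\geq1$, and put $a=4ds+4$ and $b=4s+4$. In type (II), the only ring attached to $a$ is $\bE_{ds}$, and Proposition \ref{criterion} applies with $\fb=(v^s)$. We obtain a Galois extension $L/F$ with group $G$ such that
\[
u(L)=4s+4,\qquad u(F)-4=[L:F]\cdot\bigl(u(L)-4\bigr).
\]
For $d=2$ this reads $u(F)=2u(L)-4$.
\end{example}

For a real field, $u(F)$ denotes the Elman--Lam invariant, the supremum of the dimensions of the anisotropic torsion forms. The problem of bounding it in terms of $u(F(\sqrt{-1}))$ is studied in \cite{becher,el}.

\begin{example}[Real fields]\label{real}
Let $(a,b)=(8s+4,4s+4)$ with $s\geq1$, or let $(a,b)=(6,4)$. We claim that there is a uniquely ordered field $F$ with $u(F)=a$ and $u(F(\sqrt{-1}))=b$.

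Take $k=\mathbb Q$ and $k'=\mathbb Q(\sqrt{-1})$ in Construction \ref{first}, with type (II) in the first case and type (I) in the second. Choose an ordering of $F_0$ at which $q_a$ has signature $0$. In part (i) of the construction, use only the forms that are indefinite at the chosen ordering of $F_i$. All varieties whose function fields are adjoined are smooth and have points over the real closure of $F_i$. So the ordering extends to $F_{i+1}$, and we choose such an extension.

The proof of Proposition \ref{criterion} shows that $q_a$ is anisotropic over $F$ and that $u(F(\sqrt{-1}))=b$. Every indefinite form of dimension greater than $a$ over $F$ is isotropic. In particular, every positive element is a sum of squares, so the ordering is unique. By Pfister's local-global principle, the torsion forms are those of signature $0$. Since $q_a$ is one of them, $u(F)=a$.
\end{example}

\begin{remark}
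The decrease is not explained by Galois cohomology of high degree. If $b<16$ in Theorem \ref{pairs}, the proof of Theorem \ref{classification} shows that $I^4F=0$. In particular, every integer $a\geq8$ is the $u$-invariant of a field with $I^4=0$.
\end{remark}

\begin{remark}
By Example \ref{exact}, the best constant in \eqref{EL} lies between $2$ and $4$. We do not know its value. Our method also says nothing about large growth of the $u$-invariant. In particular, it does not decide whether $u(L)$ is bounded in terms of $u(F)$ independently of $[L:F]$, or whether $u(F)<\infty$ implies $u(F(t))<\infty$ for nonreal $F$.
\end{remark}

\end{document}
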